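\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Algebraic independence of values of $E$-functions\\ and of abelian functions with complex multiplication}
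\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\FF$ be the algebraic closure of the field generated by the values of all $E$-functions at all algebraic points. We first prove that the Lindemann-Weierstrass theorem for abelian varieties with complex multiplication, and for their vector extensions, holds over $\FF$. For instance $e$, $J_0(1)$, $J_0'(1)$, $\wp(1)$ and $\zeta(1)$ are algebraically independent when the Weierstrass functions $\wp$, $\zeta$ have algebraic invariants and complex multiplication, and the corresponding elliptic logarithms of values of $E$-functions are all transcendental. We then show that the field generated by all these values contains no Liouville number and no $U$-number. Both results follow from a version of Siegel's method in several variables, in which one variable is attached to each Frobenius element of a number field.
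\end{abstract}

\section{Introduction}

This paper compares the values of $E$-functions at algebraic points with those of elliptic and abelian functions. We view $\Qbar$ as a subfield of $\C$. Following Siegel \cite{siegel}, a series $f(z)=\sum_{k\ge0}a_kz^k/k!$ with coefficients in a number field is called an $E$-function when

\smallskip

$(i)$ it is annihilated by a non-zero operator of $\Qbar(z)[d/dz]$;

\smallskip

$(ii)$ for every $\varepsilon>0$, the conjugates of $a_k$ are bounded by $k!^{\varepsilon}$ for large $k$;

\smallskip

$(iii)$ the same bound holds for the least common denominator $d_k$ of $a_0,\ldots,a_k$.

\smallskip

\noindent The values of $E$-functions at algebraic points form a ring $\EE$. We denote by $\FF$ the algebraic closure in $\C$ of its field of fractions.

\medskip

The Lindemann-Weierstrass theorem has two classical extensions. The Siegel-Shidlovskii theorem \cite{shid}, refined by Beukers \cite{beukers}, governs the algebraic relations inside $\EE$. The theorem of Philippon \cite{philippon} and W\"ustholz \cite{wustholz} concerns a Weierstrass function $\wp$ with algebraic invariants and complex multiplication (CM): its values at algebraic points which are linearly independent over the field of multiplications are algebraically independent over $\Qbar$. The first proof needs a linear differential equation, which $\wp$ does not have. The second one needs an addition theorem, which a general $E$-function does not have.

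Fischler and Rivoal \cite{frlog} proved that if $f$ is an $E$-function other than $e^{\beta z}$, then $\log f(\xi)$ is transcendental for all but finitely many $\xi\in\Qbar$. Their argument takes place inside $\EE$, because the inverse of $\log$ is itself an $E$-function. For elliptic or abelian logarithms, one has to compare $\EE$ with numbers that come from outside Siegel's theory, and it is already difficult to show that a given number does not belong to $\EE$ (see \cite{frfield}). Our first result is that there is no algebraic relation at all between the two theories.

We call \emph{CM group} a commutative algebraic group $G$ over $\Qbar$ which is an extension of a CM abelian variety $A$ by a vector group $\Ga^r$, $r\ge0$. For $u\in\Lie G(\Qbar)$, let $G_u$ be the smallest algebraic subgroup of $\Ga\times G$ whose Lie algebra contains $(1,u)$.

\begin{theo}\label{theo:1}
Let $G$ be a CM group and $u\in\Lie G(\Qbar)$. Then
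$$
\trdeg_{\FF}\FF(\exp_G u)=\trdeg_{\Qbar}\Qbar(\exp_G u)=\dim G_u-1 .
$$
This number is equal to $\dim G$ if $G$ is $A$ or its universal vector extension, and if the image of $u$ in $\Lie A$ is not tangent to a proper abelian subvariety.
\end{theo}

Since $\Qbar$ is algebraically closed, it follows that $\FF$ and the field generated by all the points $\exp_Gu$ are linearly disjoint over $\Qbar$.

The exponential map of the universal vector extension of an elliptic curve is given, in birational coordinates, by $(z,w)\mapsto(\wp(z),\wp'(z),w+\zeta(z))$. Taking for $G$ a power of this group gives the following statement.

\begin{coro}\label{coro:1}
Let $\wp$ and $\zeta$ be the Weierstrass functions of a lattice with algebraic invariants and complex multiplication by a field $k$. If $\beta_1,\ldots,\beta_m\in\Qbar$ are linearly independent over $k$, then the $2m$ numbers
$$
\wp(\beta_1),\ldots,\wp(\beta_m),\ \zeta(\beta_1),\ldots,\zeta(\beta_m)
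$$
are algebraically independent over $\FF$.
\end{coro}

For example, $e$, $J_0(1)$ and $J_0'(1)$ are algebraically independent \cite[p.~219, Theorem~4]{shid}, hence so are the five numbers $e$, $J_0(1)$, $J_0'(1)$, $\wp(1)$, $\zeta(1)$.

If $G=A$ and $u\neq0$, then $G_u$ maps onto $\Ga$ and onto a non-zero abelian variety, so that $\dim G_u\ge2$. This yields an abelian counterpart of the result of \cite{frlog}, with no exceptional set.

\begin{coro}\label{coro:2}
Let $A$ be a CM abelian variety over $\Qbar$. No point of $A(\FF)$ has a non-zero logarithm in $\Lie A(\Qbar)$. In particular, with $\wp$ as above, for any $E$-function $f$ and any $\xi\in\Qbar$, all solutions $w$ of $\wp(w)=f(\xi)$ are transcendental.
\end{coro}

Thus $\int_e^{\infty}dx/\sqrt{x^3-1}$ and $\int_0^{J_0(1)}dx/\sqrt{1-x^4}$ are transcendental. So is the ordinary logarithm of $f(\xi)+\wp(\beta)$ for any $\beta\in\Qbar^*$, because $\wp(\beta)\notin\EE$.

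The closest earlier work is a recent preprint of Bertolin \cite{bertolin}. It states, with a Tannakian argument, that the numbers $\wp(\beta_i)$ of Corollary~\ref{coro:1} remain algebraically independent over the field generated by the exponentials of algebraic numbers. As far as we know, even the algebraic independence of $J_0(1)$ and $\wp(1)$ is new. A proof of Schanuel's conjecture was announced in December 2026 \cite{openai}, but that conjecture involves the exponential function alone. We use none of \cite{bertolin, openai, philippon, wustholz}.

\medskip

Our second result is quantitative.

\begin{theo}\label{theo:2}
Let $\omega_1,\ldots,\omega_m$ belong to the field generated by $\EE$ and by the coordinates of all the points $\exp_Gu$, where $G$ is a CM group and $u\in\Lie G(\Qbar)$. There exists $c>0$ such that, for all $H\ge2$ and all $q_1,\ldots,q_m\in\Z$ with $|q_i|\le H$,
$$
\text{either}\quad\sum_{i=1}^mq_i\omega_i=0\quad\text{or}\quad\Big|\sum_{i=1}^mq_i\omega_i\Big|\ge H^{-c}.
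$$
\end{theo}

Applying this to the powers of one element, we see that this field contains no Liouville number, and no $U$-number in Mahler's classification. For elements of $\EE$, such bounds are due to Fischler and Rivoal \cite{frliouville} and to Adamczewski and Faverjon \cite{af1,af2}, with more precise exponents; we have not computed $c$.

Two questions are not settled here. The method does not apply without complex multiplication. Nor does it prove the expectation of \cite{frlog} that the ordinary logarithm of $f(\xi)$ is never a Liouville number.

\medskip

Let us describe the idea. The $k$-th Taylor coefficient of an $E$-function has size about $1/k!$ and denominator about $k!$, and Siegel's method rests on this balance. A CM function $\wp$ is balanced in another way. Its order of growth is $2$, but only half of the primes contribute substantially to its denominators, which are therefore about $k!^{1/2}$. Products of functions of the two kinds are no longer balanced. To restore the balance, we sort the primes according to their Frobenius element $g$ and give each class its own variable $y_g$. The argument of an $E$-function becomes the product of all the $y_g$, and that of an abelian function the product of half of them. Shidlovskii's lemma is then replaced by an arithmetic multiplicity estimate, in the spirit of Roth's lemma.

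Several ingredients have a history. The effect of vanishing $p$-curvatures on denominators was exploited by D.~and G.~Chudnovsky \cite{cc} and by Bost \cite{bost}. It was weighed against the order of growth by Herblot \cite{herblot}, and a similar balance appears in Gasbarri's extension \cite{gasbarri} of the Siegel-Shidlovskii theorem. Our use of the inverse of a fundamental solution is inspired by the graded Pad\'e approximations of Chudnovsky \cite{chud}, for which see also \cite{frexp}. The form of the box principle in \S\ref{sssec:constr} goes back to Perelli and Zannier \cite{pz}, and is also used in \cite{cdt}.

\medskip

In Section~\ref{sec:1} we deduce Theorem~\ref{theo:1} from a statement on fields of functions (Proposition~\ref{prop:disj}). A quantitative form of this statement is established in Section~\ref{sec:2}, and Theorem~\ref{theo:2} is derived from it in Section~\ref{sec:3}.

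\section{Proof of Theorem~\ref{theo:1}}\label{sec:1}

\subsection{Balanced series}\label{ssec:bal}

Let $K\subset\C$ be a finite Galois extension of $\Q$, with ring of integers $\Z_K$ and Galois group $\Gamma$ of order $n$. We use $n$ variables $y=(y_g)_{g\in\Gamma}$, and we write $\partial_g=\partial/\partial y_g$ and $\one=(1,\ldots,1)$. Unless otherwise stated, degrees and orders of vanishing are total ones.

The absolute values $|\cdot|_v$ of $K$ extend the usual ones of $\Q$, and $n_v=[K_v:\Q_v]/n$. If $v$ is finite, $p$ denotes the prime below $v$, and we fix a Frobenius element $g_v\in\Gamma$, so that $|g_v(x)-x^p|_v<1$ for $x\in\Z_K$. Given an integer $T\ge2$, we set for finite $v$
$$
r_{v,g}=\begin{cases}p^{-1/(p-1)}&\text{if }p\le T\text{ and }g_v=g,\\ 1&\text{otherwise.}\end{cases}
$$
For all infinite $v$ we give $r_{v,g}$ the same value $r_{\infty,g}\ge1$, determined by
\begin{equation}\label{eq:prod}
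\sum_vn_v\log r_{v,g}=0 .
\end{equation}
The primes with a given Frobenius class $\mathcal C$ have density $|\mathcal C|/n$ by Chebotarev's theorem. Above such a prime, the places with a given Frobenius element in $\mathcal C$ have total weight $1/|\mathcal C|$. Partial summation therefore gives, as $T\to\infty$,
\begin{equation}\label{eq:cheb}
\log r_{\infty,g}=\sum_{p\le T}\ \sum_{v\mid p,\ g_v=g}n_v\frac{\log p}{p-1}=\Big(\frac1n+o(1)\Big)\log T .
\end{equation}
For $P=\sum_lc_ly^l\in K[y]$, we let
$$
\|P\|_v=\max_l|c_l|_v\,r_v^l,\qquad\text{where } r_v^l=\prod_gr_{v,g}^{l_g}.
$$
These norms depend on $T$.

\medskip

A series $a\in K[[y]]$ is said to be \emph{balanced} if it has the following two properties.
\begin{enumerate}
\item[(B1)] If $a_{\le T}$ is the sum of the terms of $a$ of degree at most $T$, then
$$\sum_{v\nmid\infty}n_v\log^+\|a_{\le T}\|_v=o(T\log T).$$
\item[(B2)] For every embedding $\sigma:K\to\C$ there is a function $\theta$ with $\theta(0)=1$ such that $\theta$ and $\theta a^\sigma$ are entire functions of order at most $n$ on $\C^n$.
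\end{enumerate}
Each property is preserved by sums and products, so the balanced series form a $K[y]$-algebra $\cB$. Let $\cK$ be its field of fractions. By (B2), the elements of $\cK$ are meromorphic functions on $\C^n$. We may thus regard $\cK$ as a subfield of the field $\cM$ of germs of meromorphic functions at $\one$.

\medskip

We shall confront $\cK$ with functions whose expansion \emph{at $\one$} has algebraic coefficients. A \emph{simple algebra} is a finitely generated subalgebra $\cA=K[y,\psi_1,\ldots,\psi_s]$ of $K[[y-\one]]$ which is stable under all the $\partial_g$, and whose only ideals stable under all the $\partial_g$ are $0$ and $\cA$.

Let $\chi\in\cA$. By induction, $\partial^\kappa\chi$ is a polynomial of degree $O(|\kappa|+1)$ in $y$ and the $\psi_i$. For some integer $C_0$, its coefficients have denominator $C_0^{|\kappa|+1}$, and the sum of their moduli is at most $C_0^{|\kappa|+1}|\kappa|!$ in each embedding. Evaluating at $\one$ and dividing by $\kappa!$, we find an integer $C$ such that every Taylor coefficient $x$ of $\chi$ at $\one$ of degree at most $\mu$ satisfies
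\begin{equation}\label{eq:taylor}
|x|_v\le C^{\mu+1}\ \text{ for }v\mid\infty,\qquad C^{\mu+1}\mu!\,x\in\Z_K .
\end{equation}
In particular $\cA\subset\cM$. We denote by $\cL$ the field of fractions of $\cA$.

\begin{prop}\label{prop:disj}
For every simple algebra $\cA$, the subfields $\cK$ and $\cL$ of $\cM$ are linearly disjoint over $K(y)$.
\end{prop}

The proof is given in Section~\ref{sec:2}.

\subsection{$E$-functions and abelian functions as balanced series}\label{ssec:cm}

Let $G$ and $u$ be as in Theorem~\ref{theo:1}, and fix finitely many elements of $\EE$. Each of them is the value at $1$ of an $E$-function. Every $E$-function is annihilated by a differential operator with no singularity in $\C^*$. This is Andr\'e's theorem \cite[Theorem~4.3]{andre}, valid with Siegel's definition by \cite{lepetit} (see \cite[Remark~1]{frlog}). Hence our numbers are among the coordinates of $f(1)$, where $f={}^t(f_1,\ldots,f_N)$ is a vector of $E$-functions such that
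$$
f'=Bf,\qquad B\in M_N(\Qbar[z,1/z]).
$$

We may assume that $A\neq0$, since we can multiply $G$ by a CM elliptic curve on which the component of $u$ is $0$. Pulling $G$ back by an isogeny does not change $\dim G_u$, and replaces $\Qbar(\exp_Gu)$ with a finite extension. So we may also assume that $A$ is a product of simple CM abelian varieties $A_i$.

Let $\alpha_i\in\mathrm{End}(A_i)$ generate the field $\mathrm{End}(A_i)\otimes\Q$, which has degree $2\dim A_i$. The eigenvalues of $\alpha_i$ on $\Lie A_i$, together with their complex conjugates, are the $2\dim A_i$ distinct conjugates of $\alpha_i$. Choose a basis $(D_j)$ of $\Lie A$ such that each $D_j$ is an eigenvector of some $\alpha_{i(j)}$ in $\Lie A_{i(j)}$, with eigenvalue $\lambda_j$. We identify tangent vectors at $0$ with invariant derivations, and we write
$$
u=\sum_ju_j,\qquad\text{where }u_j\in\Lie G(\Qbar)\text{ lies above }\beta_jD_j,\quad\beta_j\in\Qbar .
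$$

Let $\Omega_A$ be an affine open neighbourhood of $0$ in $A$, and $\Omega$ its inverse image in $G$. A torsor under $\Ga^r$ over an affine variety is trivial, so $\Omega=\Omega_A\times\Ga^r$. Let $w_1,\ldots,w_r$ be the coordinates on the second factor.

We now take for $K$ a Galois number field over which all these data are defined. Set
$$
\Gamma_j=\{g\in\Gamma:\ g(\lambda_j)\text{ is an eigenvalue of }\alpha_{i(j)}\text{ on }\Lie A_{i(j)}\}.
$$
Then $\Gamma_j$ has $n/2$ elements, and it does not contain the complex conjugation $\iota$. Finally we define
\begin{equation}\label{eq:z}
z=\prod_{g\in\Gamma}y_g,\qquad z_j=\prod_{g\in\Gamma_j}y_g,\qquad\gamma(y)=\exp_G\Big(\sum_jz_ju_j\Big).
\end{equation}

\begin{prop}\label{prop:bal}
The series $f_1(z),\ldots,f_N(z)$, and $\varphi\circ\gamma$ for any $\varphi\in K[\Omega]$, are balanced.
\end{prop}

\begin{proof}
The conjugates of $f_i$ have order at most $1$ in $z$, hence at most $n$ in $y$. For $v$ finite and $k\le T$ we have $\|z^k/k!\|_v\le1$, because $|k!|_v\ge p^{-k/(p-1)}$ always, and $|k!|_v=1$ if $p>T$. So the sum in (B1) is at most $\log d_T=o(T\log T)$, and $f_i(z)$ is balanced.

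A connected commutative algebraic group over $\C$ has a quasi-projective embedding in which its exponential map is given by entire functions of order at most $2$ without common zero \cite{serre}. Apply this to the conjugates of $G$. Since $\varphi$ is regular at $0$ and $\deg z_j=n/2$, the series $\varphi\circ\gamma$ satisfies (B2).

We prove (B1) first for $\varphi\in K[\Omega_A]$. Taylor's formula reads
\begin{equation}\label{eq:taylorA}
\varphi\circ\gamma=\sum_k(D^k\varphi)(0)\prod_j\frac{(\beta_jz_j)^{k_j}}{k_j!},
\end{equation}
and only the terms with $|k|\le T$ matter. Choose an integer $N_0$, divisible by the ramified primes, with the following properties over $\Z_K[1/N_0]$:
\begin{itemize}
\item the $A_i$ extend to abelian schemes on which the $\alpha_i$ act, and the $D_j$ form a basis of the Lie algebra of their product;
\item $\Omega_A$ extends to an affine open subscheme $\mathrm{Spec}\,S$ containing the zero section, and $\varphi\in S$;
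\item the $\beta_j$ are integral, and the non-zero differences $g(\lambda_j)-\lambda_{j'}$ are units.
\end{itemize}
Each of the finitely many places dividing $N_0$ contributes $O(T)$ to the sum in (B1), since $|(D^k\varphi)(0)|_v$ and $|k!|_v^{-1}$ grow at most geometrically. The other places contribute nothing if $p>T$.

Suppose now that $p\le T$ and $p\nmid N_0$, and let $\mathfrak p$ be the prime ideal of $v$. If $g_v\in\Gamma_j$, then $\|z_j^{k_j}/k_j!\|_v\le1$ as above. Assume that $g_v\notin\Gamma_j$. In characteristic $p$, the $p$-th power of an invariant derivation is an invariant derivation, and this operation commutes with homomorphisms \cite[\S11]{mumford}. Therefore, modulo $\mathfrak p$, the derivation $D_j^p$ belongs to $\Lie A_{i(j)}$ and satisfies
$$
\alpha_{i(j)}(D_j^p)=(\lambda_jD_j)^p=g_v(\lambda_j)D_j^p .
$$
But $g_v(\lambda_j)$ is not an eigenvalue of $\alpha_{i(j)}$ modulo $\mathfrak p$. Hence $D_j^pS\subset\mathfrak pS$, and $D_j^{k_j}S\subset\mathfrak p^{\lfloor k_j/p\rfloor}S$. The exponent of $p$ in $k_j!$ is at most $\lfloor k_j/p\rfloor+k_j/(p(p-1))$. Thus \eqref{eq:taylorA} gives
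$$
\log\|(\varphi\circ\gamma)_{\le T}\|_v\le T\,\frac{\log p}{p(p-1)} .
$$
Summing over $v$ we obtain $O(T)$, which proves (B1) in this case.

It remains to consider the coordinates $w_i$. The function $u_j(w_i)$ is invariant under $\Ga^r$, so it belongs to $K[\Omega_A]$. Consequently
$$
y_g\partial_g(w_i\circ\gamma)=\sum_{j:\,g\in\Gamma_j}z_j\cdot(u_j(w_i)\circ\gamma)
$$
satisfies (B1) for every $g$. Each non-constant term of $(w_i\circ\gamma)_{\le T}$ is a term of one of these series divided by an integer between $1$ and $T$. Since $\log\mathrm{lcm}(1,\ldots,T)=O(T)$, the series $w_i\circ\gamma$ satisfies (B1) too.
\end{proof}

\subsection{Application to Theorem~\ref{theo:1}}\label{ssec:appl}

We keep the notation of \S\ref{ssec:cm}. The group $\cG=\mathrm{GL}_N\times G$ acts on $\mathbb A^N\times G$, linearly on the first factor and by translations on the second one. Let $\Psi$ be the solution of $\Psi'=B\Psi$ such that $\Psi(1)$ is the identity matrix. Near $\one$, put
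$$
Z(y)=\big(f(z),\gamma(y)\big),\qquad\Xi(y)=\Big(\Psi(z)^{-1},\ \exp_G\Big(\sum_j(1-z_j)u_j\Big)\Big)\in\cG .
$$
Then
\begin{equation}\label{eq:transport}
\Xi(y)\cdot Z(y)=Z(\one)=\big(f(1),\exp_Gu\big).
\end{equation}
Let $\cA$ be the algebra of all germs $\varphi(y,\Xi(y))$, where $\varphi$ is a regular function over $K$ on the affine variety $\mathcal X=\mathbb G_m^n\times\mathrm{GL}_N\times\Omega$.

\begin{lem}\label{lem:simple}
The algebra $\cA$ is simple.
\end{lem}

\begin{proof}
The graph of $\Xi$ is an integral manifold of $n$ commuting algebraic vector fields on $\mathbb G_m^n\times\cG$ which lift the $\partial_g$. The component of the $g$-th one is $-(\partial_gz)\,\phi\, B(z)$ at $\phi\in\mathrm{GL}_N$, and $-\sum_j(\partial_gz_j)u_j$ on $G$. These vector fields are defined over $K$, and $\Xi(\one)$ is the neutral element. Hence $\cA$ is a finitely generated subalgebra of $K[[y-\one]]$, stable under the $\partial_g$.

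Let $\Phi$ be the Zariski closure of the graph of $\Xi$ in $(\mathbb G_m^n\times\cG)(\C)$; it is irreducible. Because the Taylor coefficients lie in $K$, the set of complex points of $\mathrm{Spec}\,\cA$ is $\Phi\cap\mathcal X$. The map $\Xi$ can be continued analytically along any path in $(\C^*)^n$, and this does not change the Zariski closure of its graph. Moreover the vector fields are invariant under left translations by $\cG(\C)$. So the germ of integral manifold through any point is a translate of a continuation of the graph, and its Zariski closure has dimension $\dim\Phi$.

Let $I\neq\cA$ be an ideal stable under the $\partial_g$. Its zero set in $\Phi\cap\mathcal X$ is non-empty. By Taylor's formula, it contains the germ of integral manifold through each of its points. Hence it has dimension $\dim\Phi$, which forces $I=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:1}]
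We regard $Z$ and $Z(\one)$ as points of $\mathbb A^N\times G$ over $\cM$. Since $\Xi\in\cG(\cL)$, Eq.~\eqref{eq:transport} shows that
\begin{equation}\label{eq:fields}
\cL(Z)=\cL\big(f(1),\exp_Gu\big).
\end{equation}
The coordinates of $Z$ belong to $\cK$ by Proposition~\ref{prop:bal}. Proposition~\ref{prop:disj} thus gives
\begin{equation}\label{eq:trdeg}
\trdeg_{K(y)}K(y,Z)=\trdeg_{\cL}\cL(Z)\le\trdeg_KK\big(f(1),\exp_Gu\big).
\end{equation}

Let us bound the left-hand side from below. Renumber the $f_i$ so that $f_1(1),\ldots,f_t(1)$ is a transcendence basis of $K(f(1))$. Then $z,f_1(z),\ldots,f_t(z)$ are algebraically independent over $K$, since a relation could be divided by a power of $z-1$ and specialized at $1$. They are therefore algebraically independent over $\C$. Next, $G_u$ is the Zariski closure of the curve $\tau\mapsto(\tau,\exp_G\tau u)$. With $\ell=\dim G_u-1$, there are thus $\varphi_1,\ldots,\varphi_\ell\in K[\Omega]$ such that $\tau$ and the $\varphi_i(\exp_G\tau u)$ are algebraically independent over $\C$.

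We claim that $f_1(z),\ldots,f_t(z),\varphi_1\circ\gamma,\ldots,\varphi_\ell\circ\gamma$ are algebraically independent over $\C(y)$. Power series that are algebraically dependent over the rational functions remain so after restriction to a linear hyperplane: divide the relation by the largest possible power of the equation of the hyperplane. It is therefore enough to prove the claim on the plane where all the $y_g$ with $g\neq\iota$ have a common value $\tau$. As $\iota\notin\Gamma_j$, we have on this plane
$$
\gamma=\exp_G(\tau^{n/2}u),\qquad z=\tau^{n-1}y_\iota .
$$
The claim follows, because $\tau$ and $z$ are independent variables.

By \eqref{eq:trdeg}, the field $K(f(1),\exp_Gu)$ has transcendence degree at least $t+\ell$. So $\exp_Gu$ has transcendence degree at least $\ell$ over $K(f(1))$. This field contains the elements of $\EE$ fixed at the start of \S\ref{ssec:cm}, which were arbitrary. Hence $\trdeg_\FF\FF(\exp_Gu)\ge\ell$. Conversely, $(1,\exp_Gu)$ lies in the fibre of $G_u\to\Ga$ above $1$, which is defined over $\Qbar$ and has dimension $\ell$. This proves the two equalities of the theorem.

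Under the hypotheses of the last assertion, $G_u$ maps onto $A$, so that $(\Ga\times G)/G_u$ is a vector group. If it were non-zero, some non-zero homomorphism $\Ga\times G\to\Ga$ would vanish on $G_u$. Since $\mathrm{Hom}(G,\Ga)=0$ for $A$ and for its universal vector extension, this homomorphism would be a multiple of the first projection. Its differential would not vanish at $(1,u)$, a contradiction. Thus $G_u=\Ga\times G$.
\end{proof}

\section{A linear independence measure for balanced series}\label{sec:2}

In this section $K$ is any Galois number field and $\cA=K[y,\psi_1,\ldots,\psi_s]$ is any simple algebra. We state the measure in \S\ref{ssec:statement}, prove a multiplicity estimate in \S\ref{ssec:mult}, and carry out the Diophantine construction in \S\ref{ssec:proof}.

\subsection{Statement of the measure}\label{ssec:statement}

Let $\cA'=K(y)[\psi_1,\ldots,\psi_s]$ and $\cR=\cK\otimes_{K(y)}\cA'$. We denote by $U\mapsto\overline U$ the multiplication map $\cR\to\cM$.

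\begin{prop}\label{prop:measure}
Let $U_1,\ldots,U_m\in\cR$, $W\in\cM$ and $\omega_1,\ldots,\omega_m\in\C$ be such that $\overline{U_i}=\omega_iW$ for all $i$. There exists $c>0$ such that, for all $H\ge2$ and all integers $q_i$ with $|q_i|\le H$,
$$
\sum_{i=1}^mq_iU_i\neq0\quad\Longrightarrow\quad\Big|\sum_{i=1}^mq_i\omega_i\Big|\ge H^{-c}.
$$
\end{prop}

Taking $m=1$, $\omega_1=0$ and $q_1=1$ shows that the multiplication map is injective, which is Proposition~\ref{prop:disj}. We shall also use the following consequence.

\begin{coro}\label{coro:measure}
The conclusion of Theorem~\ref{theo:2} holds for any complex numbers $\omega_1,\ldots,\omega_m$ which, viewed as constant germs, belong to the compositum $\cK\cL$.
\end{coro}

\begin{proof}
The field $\cK\cL$ is the field of fractions of the image of $\cR$. Write $\omega_i=\overline{U_i}/W$ with a common denominator $W\neq0$. If $\sum q_i\omega_i\neq0$, then $\sum q_iU_i\neq0$ and Proposition~\ref{prop:measure} applies.
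\end{proof}

\subsection{A multiplicity estimate}\label{ssec:mult}

For a non-zero $P\in K[y]$, let
$$
h(P)=\sum_vn_v\log\|P\|_v .
$$
By \eqref{eq:prod} and the product formula, $h$ vanishes on monomials and is unchanged by non-zero scalar factors. In particular $h\ge0$. After rescaling the variables, Gauss's lemma at the finite places and Gelfond's inequality \cite[Lemma~1.6.11]{bg} at the infinite ones give
\begin{equation}\label{eq:gelfond}
\sum_ih(Q_i)\le h(P)+n\deg P\qquad\text{if }P=\prod_iQ_i .
\end{equation}

\begin{lem}\label{lem:mult}
For every $\varepsilon\in(0,1)$ there exist $\eta>0$ and $T_0$ with the following property. If $T\ge T_0$, $D>0$, and $P\in K[y]\setminus\{0\}$ satisfies $\deg P\le D$ and $h(P)\le\eta D\log T$, then $\ord_\one P\le\varepsilon D$.
\end{lem}

\begin{proof}
We argue by induction on the number of variables occurring in $P$, the case of a constant being trivial. Suppose that $\ord_\one P>\varepsilon D$, and factor $P=\prod Q_i$ into irreducible polynomials over $K$. If $T$ is large in terms of $\eta$, then $\sum h(Q_i)\le2\eta D\log T$ by \eqref{eq:gelfond}, so that
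$$
\sum_i\Big(\ord_\one Q_i-\frac\varepsilon2\deg Q_i-\frac{\varepsilon\,h(Q_i)}{4\eta\log T}\Big)>0 .
$$
Hence some irreducible factor $Q$ has order $\mu\ge1$ at $\one$ and satisfies
\begin{equation}\label{eq:Q}
\deg Q\le\frac{2\mu}\varepsilon,\qquad h(Q)\le\frac{4\eta\mu}\varepsilon\log T .
\end{equation}

\emph{Case $\mu=1$.} As $Q(\one)=0$, the polynomial $Q$ has two distinct non-zero terms $c_ly^l$ and $c_{l'}y^{l'}$. Choose $g$ with $l_g\neq l'_g$, and put $x_v=\log\|c_ly^l\|_v$, $x'_v=\log\|c_{l'}y^{l'}\|_v$. Since $\sum n_vx_v=\sum n_vx'_v=0$, we have
$$
h(Q)\ge\sum_vn_v\max(x_v,x'_v)=\frac12\sum_vn_v|x_v-x'_v| .
$$
Let $v$ be unramified, with $g_v=g$ and $1+4/\varepsilon\le p\le T$. Then
$$
\frac{x_v-x'_v}{\log p}\in\Z-\frac{l_g-l'_g}{p-1},\qquad1\le|l_g-l'_g|\le\frac2\varepsilon\le\frac{p-1}2 ,
$$
and so $|x_v-x'_v|\ge(\log p)/(p-1)$. By \eqref{eq:cheb}, $h(Q)\ge(\frac1{2n}+o(1))\log T$. This contradicts \eqref{eq:Q} when $\eta\le\varepsilon/(10n)$ and $T$ is large.

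\emph{Case $\mu\ge2$.} Let $y_g$ be a variable in which $Q$ has degree $\delta\ge1$, and let $R$ be the resultant of $Q$ and $\partial_gQ$ with respect to $y_g$. It is a non-zero polynomial in fewer variables, and
$$
\deg R\le2\delta\deg Q\le D':=4\delta\mu/\varepsilon .
$$
As a function of the coefficients of $Q$ with respect to $y_g$, the resultant is homogeneous of degree $2\delta-1$ and isobaric of weight $\delta^2$. Rescaling $y_g$ and expanding the Sylvester determinant, we get
$$
r_{v,g}^{\delta^2}\,\|R\|_v\le C_v\|Q\|_v^{2\delta-1}.
$$
Here $C_v=1$ for finite $v$. For infinite $v$ we have $\log C_v=O(\delta\deg Q)$, as one sees by bounding the determinant by the product of the sums of the moduli of the coefficients in each row. In view of \eqref{eq:prod} and \eqref{eq:Q}, for large $T$,
$$
h(R)\le2\delta\,h(Q)+O(D')\le3\eta D'\log T .
$$

Now write the Sylvester matrix in the basis $(y_g-1)^j$, $0\le j\le2\delta-2$. Its rows represent polynomials of order at least $\mu-1$ at $\one$. The entries of the column of index $j$ therefore have order at least $\mu-1-j$. Since $\mu-1\ge\mu/2\ge\varepsilon\delta/4$, it follows that
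$$
\ord_\one R\ge\sum_{j=0}^{2\delta-2}\max(0,\mu-1-j)\ge\frac\mu2\min(2\delta-1,\mu-1)\ge\frac{\varepsilon\delta\mu}8=\frac{\varepsilon^2}{32}D' .
$$
If $\eta$ is small enough, this contradicts the induction hypothesis applied to $R$, with $\varepsilon^2/33$ in place of $\varepsilon$.
\end{proof}

The next lemma plays the role of Shidlovskii's lemma. It is the only place where the condition on the ideals of $\cA$ is used.

\begin{lem}\label{lem:zero}
Fix $\chi_1,\ldots,\chi_M\in\cA$. Let $T$ tend to infinity along a sequence, and let $P_1,\ldots,P_M\in K[y]$ be polynomials of degree at most $T$ such that
\begin{equation}\label{eq:small}
\|P_j\|_v\le1\ \text{ for }v\nmid\infty,\qquad\|P_j\|_v\le T^{o(T)}\ \text{ for }v\mid\infty .
\end{equation}
If $F=\sum_jP_j\chi_j$ is non-zero, then $\ord_\one F=o(T)$.
\end{lem}

\begin{proof}
We use two classical bounds in a polynomial ring in $s$ variables over a field. Seidenberg \cite{seidenberg} proved that a strictly increasing chain of ideals $I_0\subset I_1\subset\cdots$, where $I_i$ is generated in degree at most $b(i)$, has length bounded in terms of $s$ and the function $b$. Hermann \cite{hermann} proved that if polynomials of degree at most $b$ generate the unit ideal, then $1$ is a combination of them with coefficients of degree bounded in terms of $s$ and $b$.

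Let $I_i$ be the ideal of $\cA'$ generated by the $\partial^\kappa F$ with $|\kappa|\le i$. Its inverse image in the polynomial ring $K(y)[X_1,\ldots,X_s]$ is generated in degree $O(i+1)$, uniformly in $F$. Hence $I_i=I_{i+1}$ for some $i\le J$, where $J$ does not depend on $F$. This non-zero ideal is stable under the $\partial_g$, so it contains $1$ because $\cA$ is simple. By Hermann's bound, $1$ is a $K(y)$-linear combination of the elements
\begin{equation}\label{eq:w}
\psi^\nu\partial^\kappa F,\qquad|\kappa|\le J,\quad|\nu|\le J',
\end{equation}
where $J'$ does not depend on $F$ either.

Consider the $K(y)$-vector space spanned by $1$ and the finitely many $\psi^\nu\partial^\kappa\chi_j$, with $\kappa$, $\nu$ as in \eqref{eq:w}. Fix a basis of it in which all these generators have polynomial coordinates. The coordinates of the elements \eqref{eq:w} are then combinations of the $\partial^\kappa P_j$, $|\kappa|\le J$, with fixed polynomial coefficients. Extract from \eqref{eq:w} a linearly independent family whose span contains $1$, and let $\Delta\in K[y]$ be a non-zero maximal minor of its matrix of coordinates. By Cramer's rule, $\Delta$ is a $K[y]$-linear combination of the elements \eqref{eq:w}. Therefore
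$$
\ord_\one\Delta\ge\ord_\one F-J .
$$

The minor $\Delta$ is obtained from the $P_j$ and from fixed polynomials by a bounded number of derivations, sums and products. So $\deg\Delta=O(T)$. A fixed polynomial $Q$ satisfies $\sum n_v\log^+\|Q\|_v=O(\log T)$. At a finite place, $\partial_g$ multiplies the norm by at most $r_{v,g}^{-1}$, and $\sum_{v\nmid\infty}n_v\log r_{v,g}^{-1}=O(\log T)$. At an infinite place, each operation costs a factor $T^{O(1)}$. Thus \eqref{eq:small} gives $h(\Delta)=o(T\log T)$, and $\ord_\one\Delta=o(T)$ by Lemma~\ref{lem:mult}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:measure}}\label{ssec:proof}

Assume that the proposition is false. For each integer $c\ge2$ there are then $H\ge2$ and integers $q_i$ with $|q_i|\le H$ such that
$$
U=\sum q_iU_i\neq0,\qquad\Lambda=\sum q_i\omega_i,\qquad|\Lambda|<H^{-c}.
$$
Let $T$ be the largest integer with $T^T\le H^c$. As $c\to\infty$, we have $T\to\infty$ and
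\begin{equation}\label{eq:HT}
H=T^{o(T)},\qquad|\Lambda|<T^{-T},\qquad\overline U=\Lambda W .
\end{equation}
All asymptotic notation refers to this sequence, and ``fixed'' means independent of $c$. We set $\lambda=1/(2n^2)$.

\subsubsection{Reduction modulo $U$}\label{sssec:red}

We first check that $\cR$ is an integral domain. Let $a,b\in\cB$, $b\neq0$, be such that $a/b$ is integral over $K[y]$. This meromorphic function is locally bounded and has polynomial growth, so it is a polynomial $P\in\C[y]$. Applying a $K$-linear projection $\C\to K$ to the coefficients of the identity $a=bP$ shows that $P\in K[y]$. Hence $K(y)$ is algebraically closed in $\cK$. The extension $\cK/K(y)$ is therefore regular, and $\cR$ is a domain.

Let $V_d\subset\cA'$ be the $K(y)$-span of the monomials of degree at most $d$ in the $\psi_i$. Fix $d_0$ such that all the $U_i$ lie in $\cK\otimes V_{d_0}$. For large $d$, the dimension of $V_d$ is a polynomial in $d$. We can thus fix $d$ such that the integers $M=\dim V_{d+d_0}$ and $M'=M-\dim V_d$ satisfy
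\begin{equation}\label{eq:M}
M'\le\lambda^nM/3 .
\end{equation}
Fix bases $\chi_1,\ldots,\chi_M$ of $V_{d+d_0}$ and $(\chi'_i)$ of $V_d$ made of monomials.

As $U\neq0$, the $U\chi'_i$ are linearly independent over $\cK$. Together with $M'$ of the $\chi_j$, they form a basis of $\cK\otimes V_{d+d_0}$. Passing to a subsequence and renumbering, we may assume that these are always $\chi_1,\ldots,\chi_{M'}$. Cramer's rule, followed by multiplication by a fixed non-zero element of $\cB$, gives
\begin{equation}\label{eq:cramer}
a_0\chi_j=\sum_{k=1}^{M'}a_{j,k}\chi_k+U\sum_ib_{j,i}\chi'_i\qquad(1\le j\le M).
\end{equation}
Here $a_0\neq0$, and $a_0$, $a_{j,k}$, $b_{j,i}$ are the values at $(q_1,\ldots,q_m)$ of fixed polynomials with coefficients in $\cB$. By \eqref{eq:HT}, they are linear combinations of the elements of a fixed finite set $\mathcal F\subset\cB$, with integer coefficients bounded by $T^{o(T)}$.

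For each infinite place $v$, fix an embedding $\sigma_v$ defining it and a function $\theta_v$ as in (B2), common to all elements of $\mathcal F$. Let $v_0$ be the place given by the inclusion $K\subset\C$, with $\sigma_{v_0}$ this inclusion. For any $\varepsilon>0$ and large $T$, an entire function of order at most $n$ is bounded by $e^T$ on the polydisc of radius $T^{1/n-\varepsilon}$. In view of \eqref{eq:cheb}, we may therefore choose a radius
\begin{equation}\label{eq:rho}
\rho=T^{1/n+o(1)},\qquad\rho\le\min_gr_{\infty,g},
\end{equation}
such that all the functions $\theta_v\,a_{j,k}^{\sigma_v}$ are bounded by $T^{o(T)}$ for $\max|y_g|\le\rho$.

\subsubsection{Construction of the polynomials}\label{sssec:constr}

We now construct $P_1,\ldots,P_M\in K[y]$ of degree at most $\lambda T$, not all zero and satisfying \eqref{eq:small}, such that
\begin{equation}\label{eq:pade}
R_k:=\sum_{j=1}^MP_ja_{j,k}\quad\text{has order at least $T$ at }0\qquad(1\le k\le M').
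\end{equation}
Siegel's lemma cannot be applied directly, because the $a_{j,k}$ may have poles and their Taylor coefficients are then too large. We count the possible values of the coefficients of the $R_k$ one after the other.

We use the following classical fact \cite[Chapter~V, \S1, Theorem~0]{lang}. Let $(t_v)$ be positive numbers, almost all equal to $1$, and let $t=\prod t_v^{n_v}$. The number of $x\in K$ with $|x|_v\le t_v$ for all $v$ is at most $\max(1,C_1t^n)$. It is at least $C_2t^n$ if $t_v\in|K^*|_v$ for all finite $v$. The constants $C_1,C_2>0$ depend only on $K$.

For $X\ge1$, let $\mathcal P$ be the set of $M$-tuples of polynomials of degree at most $\lambda T$ with $\|P_j\|_v\le1$ for finite $v$ and $\|P_j\|_v\le X$ for infinite $v$. Let $\nu$ be the number of coefficients in such a tuple. Rounding the bounds $r_v^{-l}$ down to the value groups costs at most a factor $\prod_{p\le T}p=e^{O(T)}$ in $t$. Hence, by \eqref{eq:prod},
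\begin{equation}\label{eq:card}
|\mathcal P|\ge\big(Xe^{-O(T)}\big)^{n\nu}.
\end{equation}

Let $\nu'$ be the total number of coefficients of degree less than $T$ in $R_1,\ldots,R_{M'}$. By \eqref{eq:M}, we have $\nu\ge2\nu'$ for large $T$. Arrange these $\nu'$ coefficients by increasing degree. Consider two tuples of $\mathcal P$ which give the same values to all the coefficients preceding that of $y^l$ in $R_k$. Form the series $R_k$ for their difference, and let $x$ be its coefficient of $y^l$. For finite $v$,
$$
|x|_v\le r_v^{-l}\max_{j}\max\big(1,\|(a_{j,k})_{\le T}\|_v\big).
$$
This series $R_k$ has order at least $|l|$. So for infinite $v$, the number $\sigma_v(x)$ is also the coefficient of $y^l$ in the \emph{entire} function $\theta_vR_k^{\sigma_v}$. Cauchy's inequality, \eqref{eq:rho} and \eqref{eq:cheb} give
$$
|x|_v\le XT^{o(T)}\rho^{-|l|}\le XT^{o(T)}r_v^{-l}.
$$
By (B1) and \eqref{eq:prod}, the product of these bounds, with exponents $n_v$, is at most $XT^{o(T)}$, uniformly in $k$ and $l$. Thus each coefficient takes at most $(XT^{o(T)})^n$ values on $\mathcal P$ once the preceding ones are prescribed. The whole list of $\nu'$ coefficients takes at most $(XT^{o(T)})^{n\nu'}$ values.

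For a suitable $X=T^{o(T)}$, this is less than the right-hand side of \eqref{eq:card}. Two distinct tuples then give the same list, and their difference satisfies \eqref{eq:small} and \eqref{eq:pade}.

\subsubsection{Upper bound on the auxiliary function}

Let $F=\sum_jP_j\chi_j\in\cA$. It is non-zero, because the $\chi_j$ are linearly independent over $K(y)$. By \eqref{eq:cramer} and \eqref{eq:HT}, we have in $\cM$
\begin{equation}\label{eq:identity}
a_0F=\sum_{k=1}^{M'}R_k\chi_k+\Lambda W\sum_{j,i}P_jb_{j,i}\chi'_i .
\end{equation}
Fix a non-zero holomorphic germ $\theta'$ at $\one$ such that $\theta'W$ is holomorphic. Fix also a closed polydisc $\mathbb D$ centred at $\one$, of radius less than $1$, in a neighbourhood of which $\theta'$, $\theta'W$ and the $\psi_i$ are holomorphic. By \eqref{eq:pade} and Schwarz's lemma,
$$
|\theta_{v_0}R_k|\le(2/\rho)^T\,T^{o(T)}=T^{-T/n+o(T)}\quad\text{on }\mathbb D .
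$$
The functions $P_j$ and $\theta_{v_0}b_{j,i}$ are bounded by $T^{o(T)}$ on $\mathbb D$, and $|\Lambda|<T^{-T}$. With $\Theta=\theta'\theta_{v_0}a_0$, Eq.~\eqref{eq:identity} therefore yields
\begin{equation}\label{eq:upper}
|\Theta F|\le T^{-T/n+o(T)}\quad\text{on }\mathbb D .
\end{equation}

It remains to divide by $\Theta$. This function lies in a fixed finite-dimensional space $\mathcal E$ of functions holomorphic near $\mathbb D$, on which we fix a norm $\|\cdot\|$. In a fixed basis of the $K$-span of $\mathcal F$, the coordinates of $a_0$ are not all zero and have logarithmic height $O(\log H)$. This basis is also linearly independent over $\C$, since it consists of series with coefficients in $K$. Liouville's inequality thus gives $\|\Theta\|\ge T^{-o(T)}$.

A non-zero function holomorphic near $\one$ has no zero on a suitable small torus $\{|y_g-1|=\varepsilon_g\}$: choose the radii so that one term of its Taylor series dominates the sum of the others. The same torus works for all nearby functions. By compactness of the unit sphere of $\mathcal E$, there is a fixed $\varepsilon_0\in(0,1)$ such that $|\Theta|\ge\varepsilon_0\|\Theta\|$ on some torus in $\mathbb D$, centred at $\one$, whose radii are at least $\varepsilon_0$. Applying Cauchy's inequality on this torus and using \eqref{eq:upper}, we see that every Taylor coefficient $x$ of $F$ at $\one$ of degree at most $T$ satisfies
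\begin{equation}\label{eq:coef}
|x|_{v_0}\le T^{-T/n+o(T)} .
\end{equation}

\subsubsection{Conclusion}

By Lemma~\ref{lem:zero}, $F$ has a non-zero Taylor coefficient $x\in K$ at $\one$ of degree $\mu=o(T)$. It satisfies \eqref{eq:coef}, and $n_{v_0}\ge1/n$. At the other infinite places, \eqref{eq:small} and \eqref{eq:taylor} give $|x|_v\le T^{o(T)}$.

At a finite place $v$, the coefficients of $P_j$ are bounded by $r_{v,g_v}^{-\lambda T}$, and so are its Taylor coefficients at $\one$. Using \eqref{eq:taylor} and \eqref{eq:cheb}, we obtain
$$
\sum_{v\nmid\infty}n_v\log|x|_v\le\lambda T\sum_{g\in\Gamma}\log r_{\infty,g}+\log\big(C^{\mu+1}\mu!\big)=(\lambda+o(1))\,T\log T .
$$
The product formula now reads
$$
0=\sum_vn_v\log|x|_v\le\Big(-\frac1{n^2}+\lambda+o(1)\Big)T\log T .
$$
This is impossible for large $T$, since $\lambda=1/(2n^2)$. Proposition~\ref{prop:measure} is proved, and with it Proposition~\ref{prop:disj} and Theorem~\ref{theo:1}. \qed

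\section{Proof of Theorem~\ref{theo:2}}\label{sec:3}

The numbers $\omega_1,\ldots,\omega_m$ involve finitely many elements of $\EE$ and finitely many points $\exp_Gu$. A product of CM groups is a CM group, so a single pair $(G,u)$ is enough. Apply the reductions of \S\ref{ssec:cm} to these data; they can only enlarge the field $\Qbar(\exp_Gu)$. Taking $K$ large enough, we get
$$
\omega_1,\ldots,\omega_m\in K\big(f(1),\exp_Gu\big).
$$
Let $\cA$ be the simple algebra of Lemma~\ref{lem:simple}. By \eqref{eq:fields}, the $\omega_i$ belong to $\cL(Z)$, and this field is contained in $\cK\cL$ by Proposition~\ref{prop:bal}. Theorem~\ref{theo:2} now follows from Corollary~\ref{coro:measure}. \qed

\noindent Keywords: $E$-functions, Complex multiplication, Lindemann-Weierstrass theorem, Algebraic independence, Liouville numbers

\bigskip

\noindent MSC 2020: 11J85 (Primary), 11J82, 11J89, 11J91 (Secondary)

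\end{document}
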